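\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Stable isolated saddles of mechanical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37J25; Secondary 70H14, 37J40}

\begin{abstract}
We show that the converse of the Lagrange--Dirichlet theorem fails for isolated equilibria of smooth mechanical systems. For every $n\geq 2$ and $1\leq k\leq n-1$, we construct a potential on $\R^n$ which has a single critical point, is topologically equivalent to a nondegenerate quadratic form of index $k$, and has a Lyapunov stable equilibrium. The potential can be chosen in any Gevrey class of order greater than $1$. In two degrees of freedom, we realize every topological type of isolated critical point other than an extremum by a potential whose equilibrium is stable for all choices of kinetic energy. The construction inserts into each valley of the potential a sequence of chambers without critical points, in which invariant tori separate the entrance from the exit.
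\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

This paper concerns the equilibria of Newton's equation
\begin{equation}\label{eq:newton}
\ddot x=-\nabla V(x),\qquad x\in\R^n,
\end{equation}
with $V$ of class $C^\infty$. The energy $H(x,y)=|y|^2/2+V(x)$, where $y=\dot x$, is conserved, so a motion of energy $E$ takes place in the Hill region $\{V\leq E\}$. We also allow the kinetic energy to be given by a Riemannian metric $g$, and then speak of the mechanical system $(g,V)$.

Suppose that $V(0)=0$ and $\nabla V(0)=0$. The equilibrium $(0,0)\in\R^{2n}$ is called (Lyapunov) stable if, for each neighborhood $\mathcal U$ of it, all solutions starting sufficiently close to $(0,0)$ remain in $\mathcal U$ for $t\geq0$. The Lagrange--Dirichlet theorem \cite{Dirichlet} says that this happens if the origin is a strict local minimum of $V$.

The converse problem goes back to Lyapunov \cite{Lyapunov}; see \cite[Chapter III]{RHL} for its history and \cite[Problem 1971-4]{Arnold} for its real-analytic version. Instability is known if the origin is a local maximum, by the work of Hagedorn \cite{Hagedorn} and Taliaferro \cite{Taliaferro}, and if the first nonzero homogeneous term of the Taylor series of $V$ takes a negative value, see Kozlov and Palamodov \cite{KP} and Kozlov \cite{Kozlov}. Real-analytic potentials with no local minimum at the origin were treated by Palamodov \cite{Pal77,Pal95}.

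For smooth potentials, the absence of a minimum is not enough. Following Painlev\'e \cite{Painleve}, Wintner \cite{Wintner} observed that $V(x)=e^{-1/x^2}\cos(1/x)$ has a stable equilibrium, because infinitely many potential barriers surround the origin. Laloy \cite{Laloy} gave a stable decoupled example in the plane in which $V$ is negative along a curve issuing from the origin. In both examples, the stability comes from oscillations of $V$, and other equilibria accumulate at the origin. This leaves the question of whether the following two conditions imply instability:
\begin{itemize}
\item[H1.] {\em The origin is an isolated critical point of $V$.}
\item[H2.] {\em The origin is not a local minimum of $V$.}
\end{itemize}
They do if $n=1$. They also do in every dimension once an arbitrarily small friction is added, see section \ref{sec:friction}. To our knowledge, the question has remained open for \eqref{eq:newton} with $n\geq2$.

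Our main result answers it in the negative. We write
$$
Q_k(x)=-x_1^2-\dots-x_k^2+x_{k+1}^2+\dots+x_n^2,
$$
and refer to section \ref{sec:gevrey} for the Gevrey classes $G^s\subset C^\infty$.

\begin{theorem}\label{thm:main}
Let $n\geq2$, $1\leq k\leq n-1$ and $s>1$. There exists a potential $V\colon\R^n\to\R$ of class $G^s$ with the following properties:
\begin{itemize}
\item[(i)] The origin is the only critical point of $V$.
\item[(ii)] $V=Q_k\circ h$ for a homeomorphism $h$ of $\R^n$ fixing the origin.
\item[(iii)] The equilibrium $(0,0)$ of \eqref{eq:newton} is stable.
\end{itemize}
In particular, conditions H1 and H2 do not imply instability.
\end{theorem}

\begin{remark}
The value $k=0$ corresponds to a minimum, and $k=n$ is excluded by Hagedorn's theorem. The class $G^1$ consists of the real-analytic functions, which is the setting of Palamodov's work. Our potentials are flat at the origin in $k+1$ of the variables.
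\end{remark}

The stability of an equilibrium may depend on the kinetic energy, as shown by Bertotti and Bolotin \cite{BB} and by Garcia and Tal \cite{GT}. One might therefore hope that H1 and H2 imply instability for a generic metric, or at least for some metric. In two degrees of freedom, this fails too. We identify $\R^2$ with $\C$.

\begin{theorem}\label{thm:plane}
For every integer $m\geq1$, there exists a smooth potential $V\colon\R^2\to\R$ with the following properties:
\begin{itemize}
\item[(i)] The origin is the only critical point of $V$.
\item[(ii)] $V=\re(h^m)$ for a homeomorphism $h$ of $\C$ which fixes the origin and restricts to a diffeomorphism of $\C\setminus\{0\}$. Here $h^m$ is the $m$-th power of the complex-valued function $h$.
\item[(iii)] For every smooth Riemannian metric $g$ defined near the origin, the equilibrium $(0,0)$ of $(g,V)$ is stable.
\end{itemize}
\end{theorem}

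\begin{remark}
Up to a homeomorphism, the functions $\re z^m$ represent all isolated critical points in the plane other than extrema, see section \ref{sec:types}. Theorem \ref{thm:plane} relies on the fact that two-dimensional tori can separate a three-dimensional energy surface. We make no claim about arbitrary metrics when $n\geq3$.
\end{remark}

Our picture of chambers and necks comes from the work of de Paulo, Kim, Salom\~ao, and Schneider \cite{dPKSS} on transverse foliations. They single out a chamber, that is, a compact piece of the energy surface which communicates with the rest through necks. They then redesign the potential outside the projection of the chamber, and make sure that the surfaces organizing the flow lie over the region where the potential is unchanged. Our construction has a similar feature, though it uses none of their theorems. Their decoupled examples also resemble our chambers. The frozen Hill's lunar problem in \cite[section 4.3]{dPKSS} has two necks on each coordinate axis. Slightly above the critical energy, a trajectory entering through a neck on one axis cannot leave through a neck on the other, since each degree of freedom keeps its own energy. Such a chamber blocks the motion although the Hill region is connected.

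The chambers in \cite{dPKSS} have a minimum of $V$ inside and a saddle at each neck, so they cannot accumulate at an isolated critical point. The new ingredient here is a blocking chamber with no critical points. It is cut out of the potential
\begin{equation}\label{eq:U}
U=\frac12\left(r^2+\frac{\theta^2}{r^2}\right)-1,
\end{equation}
where $(r,\theta)$ are polar coordinates.

The argument runs as follows. The potential \eqref{eq:U} slopes down toward $r=0$ along the ray $\theta=0$. However, a particle that comes in from the side, where $|\theta|$ is large, carries so much angular energy that it is turned back before $r$ becomes small. Since $U$ has no critical points, a piece of it is equivalent, by a diffeomorphism, to a piece of a valley of $\re z^m$. We choose this equivalence so that the origin lies beyond the side entrance, while the only way out of the valley is through small values of $r$. We deform $\re z^m$ by a diffeomorphism so that this piece becomes an undistorted copy of \eqref{eq:U}, and repeat the operation on a sequence of scales. As in the examples of Painlev\'e and Wintner, a flat factor makes the result smooth at the origin. Each copy is a barrier for all energies sufficiently close to $0$, and stability follows. For Theorem \ref{thm:plane}, we use Moser's invariant curve theorem and copies adapted to a dense set of constant metrics.

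Section \ref{sec:basics} collects the standard facts that we need. Both theorems are proved in section \ref{sec:proofs}. Section \ref{sec:applications} contains consequences for topological instability criteria and for systems with friction.

\section{Basics}\label{sec:basics}

\subsection{Confinement and re-scaling}\label{sec:rescaling}
To prove stability, it is enough to control positions.

\begin{lemma}\label{lem:criterion}
Let $V(0)=0$ and $dV(0)=0$. Assume that every neighborhood of the origin contains a compact set $K$ such that all solutions of $(g,V)$ starting sufficiently close to $(0,0)$ satisfy $x(t)\in K$ for $t\geq0$, as long as they are defined. Then $(0,0)$ is stable.
\end{lemma}

\begin{proof}
The kinetic energy of such a solution is at most $|E|+\max_K|V|$. Hence the solution exists for all $t\geq0$, and its position and velocity are small if $K$ and $|E|$ are.
\end{proof}

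Let $\sigma$ be an invertible affine map, and assume that $V\circ\sigma=\kappa U$ on an open set, where $\kappa>0$. Let $X(t)$ be a solution of $(g,V)$ with energy $E$ in the image of this set. For any $\delta>0$, the curve
\begin{equation}\label{eq:rescale}
x(\tau)=\sigma^{-1}\big(X(\delta\tau/\sqrt\kappa)\big)
\end{equation}
is a solution of $(\delta^{-2}\sigma^*g,U)$ with energy $E/\kappa$. Indeed, this substitution divides both the kinetic and the potential energy by $\kappa$.

\subsection{A first integral}
Potentials of the form $a(r)+b(\theta)/r^2$ are classically known to be separable. We need the following case, in any dimension.

\begin{lemma}\label{lem:integral}
Let $r=|x|$, and let $\theta$ be a smooth function, homogeneous of degree $0$, on an open cone in $\R^d\setminus\{0\}$. Define $U$ by \eqref{eq:U}. Then the quantity $L\geq0$ given by
$$
L^2=|x|^2|\dot x|^2-\langle x,\dot x\rangle^2+\theta^2
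$$
is constant along the solutions of $\ddot x=-\nabla U(x)$. Moreover, $L\geq|\theta|$, and the energy is
\begin{equation}\label{eq:energy}
e=\frac12\left(\dot r^2+r^2+\frac{L^2}{r^2}\right)-1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\dot x^\perp$ be the component of $\dot x$ orthogonal to $x$. Then $L^2=r^2|\dot x^\perp|^2+\theta^2$, which gives the last two assertions. Since $\nabla\theta$ is orthogonal to $x$, the component of $\nabla U$ orthogonal to $x$ is $r^{-2}\theta\nabla\theta$. Hence
$$
\frac{d}{dt}\big(|x|^2|\dot x|^2-\langle x,\dot x\rangle^2\big)=2r^2\langle\dot x^\perp,\ddot x\rangle=-2\theta\dot\theta.\qedhere
$$
\end{proof}

\subsection{Embedded disks and Gevrey functions}\label{sec:gevrey}
The potential will be deformed by means of the disk theorem.

\begin{theorem}[Palais \cite{Palais}, see {\cite[Chapter 8, Theorem 3.1]{Hirsch}}]\label{thm:disk}
Let $f_0,f_1$ be orientation-preserving smooth embeddings of a closed disk into a connected open set $O\subset\R^2$. Then there is a diffeomorphism $\Phi$ with compact support in $O$ such that $\Phi\circ f_0=f_1$.
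\end{theorem}

A smooth function $f$ is of class $G^s$, $s\geq1$, if on each compact set there is a constant $C$ with $|\partial^\alpha f|\leq C^{N+1}(N!)^s$ for all multi-indices $\alpha$, where $N=|\alpha|$. The class $G^s$ contains the real-analytic functions and is closed under products and compositions. For $s>1$, it contains cutoff functions, which can be taken monotone in one variable. See \cite[Chapter 1]{Rodino}.

\subsection{Invariant curves}
An embedding of an annulus $\R/2\pi\Z\times[L_1,L_2]$ into $\R/2\pi\Z\times\R$ has the intersection property if every smooth graph over $\R/2\pi\Z$ in the annulus meets its image. Exact symplectic maps have this property.

\begin{theorem}[Moser \cite{Moser}]\label{thm:moser}
Let $\alpha$ be a smooth function on $[L_1,L_2]$ with $\alpha'\neq0$ everywhere. There is an integer $N$ such that every smooth embedding which has the intersection property and is sufficiently $C^N$-close to $(\varphi,L)\mapsto(\varphi+\alpha(L),L)$ has an invariant closed curve which is a graph over $\R/2\pi\Z$.
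\end{theorem}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:plane}}\label{sec:proofs}

The two theorems share one construction, which has the following steps:
\begin{itemize}
\item In section \ref{sec:chamber}, we define the chamber and show that its entrances are not connected to its exit by trajectories of energy near $0$. We also find coordinates in which $U$ is a linear function.
\item In section \ref{sec:persistence}, we show that this barrier survives small changes of the metric. This step is needed only for Theorem \ref{thm:plane}.
\item In section \ref{sec:insert}, we insert a sequence of affine copies of the chamber into each valley of $\re z^m$.
\item In section \ref{sec:confine}, we prove that any path leaving a neighborhood of the origin within a low Hill region must run through one of the copies, from an entrance to the exit.
\item The copies are chosen, and the proofs completed, in sections \ref{sec:proofmain} and \ref{sec:proofplane}.
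\end{itemize}

\subsection{A chamber without critical points}\label{sec:chamber}
Consider the potential \eqref{eq:U} on the slit plane $\mathcal S=\{\zeta=re^{i\theta}: r>0,\ |\theta|<\pi\}$. The chamber lies over the polar rectangle
$$
B=\{1/3\leq r\leq2,\ |\theta|\leq3/4\}.
$$
Its entrances are the sides $|\theta|=3/4$, and its exit is the side $r=1/3$. On the remaining side $r=2$ we have $U\geq1$.

\begin{definition}\label{def:crossing}
A crossing is a continuous path in $B$ which starts on $\{|\theta|=3/4\}$ and ends on $\{r=1/3\}$.
\end{definition}

We shall use several times that, by \eqref{eq:energy},
\begin{equation}\label{eq:small}
e\leq\frac1{10}\ \text{ and }\ r\leq\frac13\quad\Longrightarrow\quad L^2\leq r^2\Big(\frac{11}5-r^2\Big)\leq\frac{94}{405}<\frac14.
\end{equation}

\begin{proposition}\label{prop:barrier}
In the setting of Lemma \ref{lem:integral}, no solution of energy $e\leq1/10$ passes both through a point with $|\theta|=3/4$ and through a point with $r=1/3$.
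\end{proposition}

\begin{proof}
At the first point $L\geq3/4$, and at the second $L<1/2$ by \eqref{eq:small}. But $L$ is constant.
\end{proof}

Next we straighten the level curves of $U$. Let $F=r+i\theta/r$, so that $U=|F|^2/2-1$, and define
$$
\psi\colon\mathcal S\to\C,\qquad\psi=U+i\Big(\arg F-\frac\pi4\Big),
$$
with $\arg F\in(-\pi/2,\pi/2)$. We also set
$$
\Omega=\{r\geq1/3,\ U\leq1/10\}\subset\mathcal S,\qquad\Gamma=\Omega\cap\{r=1/3\}.
$$

\begin{lemma}\label{lem:psi}
The following statements hold:
\begin{itemize}
\item[(i)] $\psi$ is a real-analytic orientation-preserving diffeomorphism onto an open subset of $\C$, and $\re\psi=U$.
\item[(ii)] $\psi$ maps $\{|\theta|<1\}$ into $\C\setminus[0,+\infty)$.
\item[(iii)] $\Omega$ is compact, and $\psi(\Omega)$ is a neighborhood of $0$.
\item[(iv)] $\Gamma\subset\partial\Omega\subset\Gamma\cup\{U=1/10\}$, and $|\theta|<1/2$ on $\Gamma$.
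\end{itemize}
\end{lemma}

\begin{proof}
The map $(r,\theta)\mapsto F$ is injective, has Jacobian $1/r$, and takes values in the right half-plane. On this half-plane, $F\mapsto(|F|^2/2,\arg F)$ is injective with Jacobian $1$. This proves (i).

If $\psi$ is real at a point, then $\theta=r^2$ and $U=r^2-1$ there. So $\psi\in[0,+\infty)$ implies $\theta\geq1$, which proves (ii).

On $\Omega$ we have $r^2\leq|F|^2\leq11/5$ and $|\theta|=|\re F\cdot\im F|\leq|F|^2/2\leq11/10$. Hence $\Omega$ is a compact subset of $\mathcal S$. The point $r=\theta=1$ lies in its interior and is mapped to $0$. This proves (iii).

The inclusions in (iv) are clear. The bound on $\theta$ is \eqref{eq:small} applied to a state with zero velocity.
\end{proof}

We fix once and for all a smoothly embedded closed disk $\D\subset\{|\theta|<1\}$ which contains $B$ in its interior.

\subsection{Persistence of the barrier}\label{sec:persistence}

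\begin{proposition}\label{prop:persist}
There exist $\varepsilon>0$ and a $C^\infty$-neighborhood $\mathcal G$ of the Euclidean metric on $\D$ such that, for $g\in\mathcal G$, no solution of $(g,U)$ with energy in $(-\varepsilon,\varepsilon)$ is a crossing.
\end{proposition}

\begin{proof}
Let $H_g$ be the Hamiltonian of $(g,U)$. In the canonical coordinates $(r,\theta,p_r,p_\theta)$, the Hamiltonian for the Euclidean metric is
$$
H_0=\frac12\Big(p_r^2+r^2+\frac{L^2}{r^2}\Big)-1,\qquad L^2=p_\theta^2+\theta^2.
$$
Consider the set
$$
\mathcal T=\{|H_0|<1/10,\ 1/2<L<3/4\}\subset T^*\mathcal S.
$$
On $\mathcal T$ we have $|\theta|<3/4$ and $r<2$, and also $r>1/3$ by \eqref{eq:small}. Thus $\mathcal T$ lies over the interior of $B$. Each common level of $H_0$ and $L$ in $\mathcal T$ is a regular torus. It is the product of a circle in the $(\theta,p_\theta)$-plane with the curve $p_r^2+r^2+L^2/r^2=2(1+H_0)$, which is an oval because $L<1+H_0$. The actions are
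$$
I_1=\frac1{2\pi}\oint p_r\,dr=\frac{1+H_0-L}2,\qquad I_2=\frac1{2\pi}\oint p_\theta\,d\theta=\frac{L^2}2.
$$
The first formula is the usual radial action of the planar harmonic oscillator with energy $1+H_0$ and angular momentum $L$. In action-angle coordinates $(I_1,I_2,\varphi_1,\varphi_2)$ on $\mathcal T$, we obtain
$$
H_0=2I_1+\sqrt{2I_2}-1,\qquad\dot\varphi_1=2,\qquad\dot\varphi_2=1/L.
$$
Hence the first return map to $\{\varphi_1=0\}$ in $H_0^{-1}(0)$ is the twist map
\begin{equation}\label{eq:twist}
(\varphi_2,L)\mapsto(\varphi_2+\pi/L,\,L).
\end{equation}

Now let $g$ be close to the Euclidean metric and $|e|$ be small. The momenta on $H_g^{-1}(e)$ over $B$ are uniformly bounded, so $H_0$ is uniformly close to $0$ there. Since $\partial H_0/\partial I_1=2$, the set
$$
Y=\{H_g=e,\ 0.55\leq L\leq0.7\}\cap T^*B
$$
is contained in $\mathcal T$ and is a graph over the variables $(L,\varphi_1,\varphi_2)$. Moreover, $\dot\varphi_1>0$ on $Y$. The first return map of $H_g$ to $Y\cap\{\varphi_1=0\}$ is defined for $0.6\leq L\leq0.65$, and it is $C^\infty$-close to \eqref{eq:twist}. By the Poincar\'e--Cartan integral invariant, it preserves the integral of $I_2\,d\varphi_2$ over closed curves. It is therefore exact symplectic, and Theorem \ref{thm:moser} provides an invariant curve. The trajectories through this curve form an invariant torus which separates the two boundary components of $Y$.

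Suppose that a solution of energy $e$ is a crossing. Then $L\geq3/4$ at its initial point. At its final point, $H_0\leq1/10$, and so $L<1/2$ by \eqref{eq:small}. Hence some arc of the solution lies in $Y$ and joins its two boundary components. This arc meets the invariant torus, a contradiction.
\end{proof}

\subsection{Inserting the chambers}\label{sec:insert}
Fix $m\geq1$ and let $P(z)=\re z^m$. The map $z\mapsto z^m$ sends each sector
$$
\Sigma_j=\{z\neq0:\ 2\pi(j-1)/m<\arg z<2\pi j/m\},\qquad j=1,\dots,m,
$$
biholomorphically onto $\C\setminus[0,+\infty)$. Each sector contains one component of $\{P<0\}$, which we call a valley. By Lemma \ref{lem:psi}, there are real-analytic orientation-preserving embeddings
$$
\psi_j\colon\D\to\Sigma_j,\qquad\psi_j(\zeta)^m=\psi(\zeta).
$$
Choose $0<a<b$ so that the annulus $A=\{a<|z|<b\}$ contains all the disks $\psi_j(\D)$, and fix $0<\lambda<a/b$. The annuli $A_l=\lambda^lA$, $l\geq0$, have pairwise disjoint closures.

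The input of the construction is a family of orientation-preserving affine maps
\begin{equation}\label{eq:data}
\sigma_{l,j}\colon\R^2\to\R^2,\qquad\sigma_{l,j}(\D)\subset A_l\cap\Sigma_j,\qquad l\geq0,\quad1\leq j\leq m.
\end{equation}
Each $A_l\cap\Sigma_j$ is connected. By Theorem \ref{thm:disk}, there is a diffeomorphism $\Phi_l$ of $\C$, with compact support in $\bigcup_j(A_l\cap\Sigma_j)$, such that
\begin{equation}\label{eq:match}
\Phi_l\circ\sigma_{l,j}=\lambda^l\psi_j\quad\text{near }B,\qquad j=1,\dots,m.
\end{equation}
Let $\Phi$ be equal to $\Phi_l$ on $A_l$ for every $l$, and to the identity elsewhere. Since $\Phi$ preserves each $A_l$, it is a homeomorphism of $\C$ and a diffeomorphism of $\C\setminus\{0\}$.

The function $P\circ\Phi$ need not be smooth at the origin, so we multiply it by a factor which is constant on each $A_l$. Let $\beta$ be a smooth nondecreasing function with $\beta=0$ on $(-\infty,\lambda b]$ and $\beta=1$ on $[a,+\infty)$. Given positive numbers $\rho_l$ decreasing to $0$, put
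$$
\rho(t)=\sum_{l\geq0}(\rho_l-\rho_{l+1})\,\beta(t/\lambda^l).
$$
On $(0,+\infty)$, the function $\rho$ is smooth, positive and nondecreasing, and $\rho=\rho_l$ on $[\lambda^la,\lambda^lb]$. We define
\begin{equation}\label{eq:V}
V(z)=\rho(|z|)\,P(\Phi(z)).
\end{equation}

\begin{proposition}\label{prop:potential}
The potential \eqref{eq:V} has the following properties:
\begin{itemize}
\item[(i)] $V=P\circ h$, where $h$ is a homeomorphism of $\C$ which preserves each $\Sigma_j$ and restricts to a diffeomorphism of $\C\setminus\{0\}$. In particular, $V$ has no critical points in $\C\setminus\{0\}$.
\item[(ii)] $V\circ\sigma_{l,j}=\kappa_lU$ near $B$, where $\kappa_l=\rho_l\lambda^{lm}$.
\item[(iii)] If $\rho_l$ decreases fast enough, then $V$ is smooth on $\C$ and flat at the origin.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\rho(|\Phi(z)|)=\rho(|z|)$ for all $z$. Hence $V=P\circ h$, where $h$ is the composition of $\Phi$ with the radial map $z\mapsto\rho(|z|)^{1/m}z$. The function $t\mapsto t\rho(t)^{1/m}$ is a diffeomorphism of $(0,+\infty)$, and (i) follows. Statement (ii) follows from \eqref{eq:match} and $P\circ\psi_j=\re\psi=U$.

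On the shell $S_l=\{\lambda^{l+1}b\leq|z|\leq\lambda^lb\}$ we have
\begin{equation}\label{eq:shell}
V(z)=\big(\rho_{l+1}+(\rho_l-\rho_{l+1})\beta(|z|/\lambda^l)\big)\,P(\Phi_l(z)).
\end{equation}
Thus $\|V\|_{C^l(S_l)}\leq C_l\rho_l$, where $C_l$ does not depend on the sequence $(\rho_l)$. If $C_l\rho_l\to0$, then $V$ and all its derivatives tend to $0$ at the origin. This proves (iii).
\end{proof}

\subsection{Paths leaving the origin}\label{sec:confine}
The next statement is purely topological. It shows that the motion outside the chambers, over which we have no control, does not matter.

\begin{proposition}\label{prop:confine}
There exist compact neighborhoods $K_l$ of $0\in\C$ with diameters tending to $0$, neighborhoods $N_l\subset K_l$ of $0$, and numbers $0<c_l\leq\kappa_l/10$ with the following property. Every continuous path in $\{V\leq c_l\}$ which starts in $N_l$ and leaves $K_l$ contains a subpath of the form $\sigma_{l,j}\circ\zeta$, where $\zeta$ is a crossing and $1\leq j\leq m$.
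\end{proposition}

\begin{proof}
Consider the proper continuous map $f_l(z)=(\Phi(z)/\lambda^l)^m$. By \eqref{eq:match},
\begin{equation}\label{eq:fl}
f_l\circ\sigma_{l,j}=\psi\quad\text{near }B.
\end{equation}
Set $K_l=f_l^{-1}(\psi(\Omega))$. By Lemma \ref{lem:psi}(iii), this is a compact neighborhood of $0$. Since $\Phi(K_l)=\lambda^l\Phi(K_0)$ and $\Phi^{-1}$ is continuous at $0$, the diameter of $K_l$ tends to $0$.

By Lemma \ref{lem:psi}(iv), the boundary of $K_l$ lies in the union of the compact sets
$$
Z_l=f_l^{-1}\big(\psi(\Omega\cap\{U=1/10\})\big)\quad\text{and}\quad f_l^{-1}(\psi(\Gamma))=\bigcup_{j=1}^m\sigma_{l,j}(\Gamma).
$$
The last equality follows from \eqref{eq:fl}, because $\Gamma\subset B$ and every nonzero point has exactly $m$ preimages under $f_l$. On $Z_l$ we have $\re f_l=1/10$, and hence $V>0$. Choose $0<c_l\leq\kappa_l/10$ with $c_l<\min_{Z_l}V$. Let $N_l$ be a disk around $0$ which lies in the interior of $K_l$ and is disjoint from $A_l$.

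Let $z(t)$, $t\geq0$, be a path as in the statement, and let $t_1$ be the first time at which it meets $\partial K_l$. The path avoids $Z_l$, so $z(t_1)\in\sigma_{l,j}(\Gamma)$ for some $j$. Write $\sigma=\sigma_{l,j}$ and $\zeta(t)=\sigma^{-1}(z(t))$. By \eqref{eq:fl} and the injectivity of $\psi$,
\begin{equation}\label{eq:local}
\sigma^{-1}(K_l)\text{ and }\Omega\text{ coincide in a neighborhood of }B.
\end{equation}
For $t$ slightly smaller than $t_1$, the point $\zeta(t)$ therefore lies in $\Omega$ and is close to $\Gamma$. So it satisfies $1/3\leq r<2$ and $|\theta|<1/2$, and belongs to $B$.

Let $[t_0,t_1]$ be the largest interval ending at $t_1$ on which $\zeta(t)\in B$. We have just seen that $t_0<t_1$, and $t_0>0$ because $z(0)\notin A_l$. Hence $\zeta(t_0)\in\partial B$. By Proposition \ref{prop:potential}(ii), $U(\zeta(t_0))\leq c_l/\kappa_l\leq1/10$, which excludes the side $r=2$. If $\zeta(t_0)$ were on the side $r=1/3$, it would lie in $\Gamma\subset\partial\Omega$. Then \eqref{eq:local} would give $z(t_0)\in\partial K_l$, contrary to the choice of $t_1$. Thus $|\theta|=3/4$ at $\zeta(t_0)$, and $\zeta|_{[t_0,t_1]}$ is a crossing.
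\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
We first treat the case $n=k+1$, by rotating a planar potential about an axis. Take $m=2$, so that $\Sigma_1$ is the upper half-plane. Fix $u_0\in(a,b)$ and let
$$
\sigma_1(\zeta)=u_0+i\delta\zeta.
$$
Since $\re\zeta>0$ on $\D$, we have $\sigma_1(\D)\subset A\cap\Sigma_1$ for small $\delta>0$. Note that the center $\sigma_1(0)$ of the polar coordinates lies on the real axis, which will be the axis of rotation. Let $\sigma_2=-\sigma_1$. In \eqref{eq:data} and \eqref{eq:match} we make the self-similar choice
$$
\sigma_{l,j}=\lambda^l\sigma_j,\qquad\Phi_l(z)=\lambda^l\Phi_0(z/\lambda^l).
$$

Write $s=s'+\nu$ with $s'>1$ and $\nu>0$. We take $\beta$ of class $G^{s'}$, and claim that $\Phi_0$ can be taken of class $G^{s'}$ as well. The diffeomorphism $\Phi_0$ given by Theorem \ref{thm:disk} equals $\psi_j\circ\sigma_j^{-1}$ on $\sigma_j(\D)$. It is thus real-analytic outside a compact subset of the open set
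$$
O=\bigcup_{j=1,2}\big((A\cap\Sigma_j)\setminus\sigma_j(B)\big).
$$
Let $\chi\in G^{s'}$ have compact support in $O$ and be equal to $1$ near that subset. Let $p$ be a polynomial map of $\R^2$ sufficiently $C^1$-close to $\Phi_0$ on the support of $\chi$. Then $(1-\chi)\Phi_0+\chi p$ is a diffeomorphism of class $G^{s'}$. It has compact support in $\bigcup_j(A\cap\Sigma_j)$ and still satisfies \eqref{eq:match}, which proves the claim.

Put $\rho_l=\exp(-\lambda^{-l/\nu})$, let $V$ be given by \eqref{eq:V}, and define
$$
\widetilde V=V\circ\Pi\colon\R\times\R^k\to\R,\qquad\Pi(u,\xi)=u+i|\xi|.
$$

\medskip
\noindent{\em Regularity.} The map $\Phi_0$ is the identity near the real axis. Hence $W=P\circ\Phi_0\circ\Pi$ equals $u^2-|\xi|^2$ near $\{\xi=0\}$, and it is of class $G^{s'}$ on $\R^{k+1}$. It follows that $\widetilde V$ is of class $G^{s'}$ away from the origin. By \eqref{eq:shell},
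$$
\widetilde V(\lambda^lx)=\lambda^{2l}\big(\rho_{l+1}+(\rho_l-\rho_{l+1})\beta(|x|)\big)W(x),\qquad\lambda b\leq|x|\leq b.
$$
So there is a constant $C$, independent of $l$ and $N$, such that the derivatives of order $N$ of $\widetilde V$ on $\Pi^{-1}(S_l)$ are bounded by
$$
C^{N+1}(N!)^{s'}\rho_l\lambda^{-lN}.
$$
For fixed $N$, this tends to $0$ as $l\to\infty$. Hence $\widetilde V$ is smooth, and flat at the origin. Moreover, with $t=\lambda^{-l/\nu}$,
$$
\rho_l\lambda^{-lN}=\big(t^Ne^{-t/\nu}\big)^\nu\leq\big(\nu^NN!\big)^\nu.
$$
Therefore $\widetilde V$ is of class $G^s$.

\medskip
\noindent{\em Properties (i) and (ii).} Where $\xi\neq0$, the map $\Pi$ is a submersion, so $d\widetilde V\neq0$ by Proposition \ref{prop:potential}(i). On the axis, $\widetilde V(u,0)=\rho(|u|)u^2$ has nonzero derivative for $u\neq0$. This proves (i).

The homeomorphism $h$ of Proposition \ref{prop:potential}(i) preserves the upper half-plane and the real axis. Hence
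$$
\tilde h(u,\xi)=\Big(\re h(u+i|\xi|),\ \im h(u+i|\xi|)\,\frac{\xi}{|\xi|}\Big),\qquad\tilde h(u,0)=(h(u),0),
$$
is a homeomorphism of $\R^{k+1}$, and $\widetilde V=(u^2-|\xi|^2)\circ\tilde h$. After a permutation of the coordinates, this is (ii).

\medskip
\noindent{\em Property (iii).} Fix $l$. Let $X(t)$ be a solution of $\ddot X=-\nabla\widetilde V(X)$ with $\Pi(X(0))\in N_l$ and energy $E\leq c_l$. These conditions hold for all initial data near $(0,0)$. The path $\Pi(X(t))$ lies in $\{V\leq c_l\}$. Suppose that it leaves $K_l$. By Proposition \ref{prop:confine}, it has a subpath $\sigma_{l,j}\circ\zeta$, where $\zeta$ is a crossing. Since $\Pi$ takes values in the closed upper half-plane, $j=1$.

Introduce coordinates $x=(x_0,x')\in\R\times\R^k$ by the similarity $X=\lambda^l\big((u_0,0)+\delta x\big)$. Then
$$
\sigma_{l,1}^{-1}(\Pi(X))=|x'|-ix_0=re^{i\theta},\qquad r=|x|,\quad\theta=-\arcsin\frac{x_0}{|x|}.
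$$
The function $\theta$ is smooth and homogeneous of degree $0$ on the cone $\{x'\neq0\}$. By Proposition \ref{prop:potential}(ii), $\widetilde V=\kappa_lU$ near the part of the solution under consideration. The re-scaling \eqref{eq:rescale}, with factor $\lambda^l\delta$, turns this part into a solution of $\ddot x=-\nabla U(x)$ with energy $E/\kappa_l\leq1/10$ which runs from $|\theta|=3/4$ to $r=1/3$. This contradicts Proposition \ref{prop:barrier}.

Hence $X(t)$ stays in the compact set $\Pi^{-1}(K_l)$. These sets shrink to the origin as $l\to\infty$, and Lemma \ref{lem:criterion} gives (iii).

\medskip
If $n>k+1$, we use the potential $\widetilde V(u,\xi)+|w|^2$, where $w\in\R^{n-k-1}$. It is of class $G^s$ and satisfies (i) and (ii). Its flow is the product of the flow of $\widetilde V$ with that of a harmonic oscillator, so (iii) holds as well.\qed

\subsection{Proof of Theorem \ref{thm:plane}}\label{sec:proofplane}
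Let $(M_l)_{l\geq0}$ be a sequence of $2\times2$ matrices with positive determinant, such that every positive-definite symmetric matrix is the limit of a subsequence. Choose points $p_{l,j}\in A_l\cap\Sigma_j$, and numbers $0<\delta_l\leq2^{-l}$ so small that the maps
$$
\sigma_{l,j}(\zeta)=p_{l,j}+\delta_lM_l\zeta
$$
satisfy \eqref{eq:data}. Let $V$ be the potential \eqref{eq:V}, with $\rho_l$ as in Proposition \ref{prop:potential}(iii). That proposition gives (i) and (ii).

Let $g$ be a smooth metric near the origin, viewed as a function with values in the positive-definite symmetric matrices. Take a subsequence along which $M_l\to g(0)^{-1/2}$. Along it, $\sigma_{l,j}\to0$ in $C^\infty(\D)$ for each $j$. Hence the metrics
$$
g_{l,j}=\delta_l^{-2}\sigma_{l,j}^*g=M_l^T\,(g\circ\sigma_{l,j})\,M_l
$$
converge in $C^\infty(\D)$ to the Euclidean metric. There are thus arbitrarily large $l$ such that $g$ is defined near $K_l$ and all the metrics $g_{l,1},\dots,g_{l,m}$ belong to the set $\mathcal G$ of Proposition \ref{prop:persist}.

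Fix such an $l$. Consider a solution of $(g,V)$ which starts in $N_l$ and has energy $|E|<\min\{c_l,\varepsilon\kappa_l\}$. If it leaves $K_l$, then it contains a subpath $\sigma_{l,j}\circ\zeta$, where $\zeta$ is a crossing, by Proposition \ref{prop:confine}. By Proposition \ref{prop:potential}(ii) and \eqref{eq:rescale}, a reparametrization of $\zeta$ is a solution of $(g_{l,j},U)$ with energy $E/\kappa_l\in(-\varepsilon,\varepsilon)$. This contradicts Proposition \ref{prop:persist}. So the solution stays in $K_l$, and Lemma \ref{lem:criterion} gives (iii).\qed

\section{Applications}\label{sec:applications}

\subsection{Topological types in the plane}\label{sec:types}
Two germs of functions vanishing at the origin are topologically equivalent if they differ by composition with a germ of homeomorphism. In two degrees of freedom, we can now say exactly which topological types force instability.

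\begin{corollary}\label{cor:types}
Let $V_0$ be a smooth function on $\R^2$ with $V_0(0)=0$ and an isolated critical point at the origin. The following statements are equivalent:
\begin{itemize}
\item[(i)] The origin is a local maximum of $V_0$.
\item[(ii)] The equilibrium $(0,0)$ of \eqref{eq:newton} is unstable for every smooth $V$ which satisfies H1 and is topologically equivalent to $V_0$.
\item[(iii)] For every such $V$, there is a smooth metric $g$ for which the equilibrium $(0,0)$ of $(g,V)$ is unstable.
\end{itemize}
\end{corollary}

\begin{proof}
A local extremum which is an isolated critical point is strict. Hagedorn's theorem \cite{Hagedorn} states that a strict local maximum of a $C^2$ potential is unstable. Hence (i) implies (ii), and (ii) clearly implies (iii).

Assume that (i) fails. If the origin is a local minimum of $V_0$, then (iii) fails by the Lagrange--Dirichlet theorem. Otherwise, we use that a smooth function in the plane is topologically equivalent to $\re z^m$, for some $m\geq1$, near any isolated critical point which is not an extremum \cite{Prishlyak}. Then (iii) fails by Theorem \ref{thm:plane}.
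\end{proof}

\subsection{The index of a stable equilibrium}
The Poincar\'e--Hopf index of the vector field $(y,-\nabla V(x))$ at $(0,0)$ equals the local degree of $\nabla V$. A nondegenerate equilibrium of negative index has a positive real eigenvalue and is unstable. This is the mechanism behind Kelvin's theorem on odd degrees of instability. It does not extend to isolated equilibria.

\begin{corollary}
For every integer $d\leq0$, there is a smooth potential on $\R^2$ for which \eqref{eq:newton} has a single equilibrium, which is stable and has index $d$. No other solution converges to it as $t\to+\infty$ or as $t\to-\infty$.
\end{corollary}

\begin{proof}
Take the potential constructed for Theorem \ref{thm:plane} with $m=1-d$. It equals $\rho_0\re z^m$ for $|z|\geq b$ and has no critical points other than the origin. Hence $\nabla V$ has local degree $1-m=d$. A nonconstant solution converging to the equilibrium as $t\to-\infty$ would contradict stability. The case $t\to+\infty$ follows by reversing time.
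\end{proof}

\subsection{Instability caused by friction}\label{sec:friction}
Friction is known to destroy stability that is due to gyroscopic forces. The equilibria above behave in the same way, although no such forces are present. The argument is classical, see \cite[Chapter III]{RHL}.

\begin{corollary}
Let $V$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:plane}. The equilibrium $(0,0)$ of
$$
\ddot x+\gamma\dot x=-\nabla V(x)
$$
is stable for $\gamma=0$ and unstable for every $\gamma>0$.
\end{corollary}

\begin{proof}
Let $\gamma>0$, so that $\dot H=-\gamma|\dot x|^2$. Consider a solution starting at rest at a point where $V<0$. Such points exist arbitrarily close to the origin. If the solution were bounded for $t\geq0$, then LaSalle's invariance principle would show that its $\omega$-limit set consists of equilibria with negative energy. There are none, so the solution is unbounded.
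\end{proof}

\end{document}
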